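\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Sn}{\mathcal{S}}
\newcommand{\one}{\mathbf{1}}

\begin{document}
\title{Random permutations are universal with superexponentially high probability}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
He and Kwan proved that a random permutation of length $2000k^2\log\log k$ contains every pattern of length $k$ with probability $1-o(1)$. We show that length $(1+\eps)k^2$ is enough, and that at this length the probability of failure is already at most $\exp(-k^{1+c/\log\log k})$. In particular, every pattern of length $k$ is avoided with probability $o(1/k!)$, as He and Kwan suggested might be the case. We also show that in their random matrix model the failure probability is at least $\exp(-k^{1+o(1)})$, so the matrix analogue of their conjectured bound $\exp(-k^{3/2+o(1)})$ is false.
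\end{abstract}

\section{Introduction}

How large must a random structure be before it contains all small structures of its kind, and how unlikely is it to miss one? We study these questions for permutations. Write $\Sn_n$ for the set of permutations of $[n]=\{1,\dots,n\}$. A permutation $\sigma\in\Sn_n$ \emph{contains} a pattern $\pi\in\Sn_k$ if some subsequence of $\sigma$ has the same relative order as $\pi$, and otherwise it \emph{avoids} $\pi$. It is \emph{$k$-universal} if it contains all $k!$ patterns of length $k$.

By the work of Logan and Shepp~\cite{LS} and of Vershik and Kerov~\cite{VK}, a uniformly random $\sigma\in\Sn_n$ is unlikely to contain the increasing pattern unless $n\ge(1/4-o(1))k^2$. Alon (see~\cite{Arr}) conjectured that $k^2/4$ is also the threshold for $k$-universality, and noted that $n=O(k^2\log k)$ suffices. He and Kwan~\cite{HK} lowered this to $n=2000k^2\log\log k$. More recently, Altschuler, Dubroff and Tikhomirov~\cite{ADT} showed that any \emph{single} pattern can be found, even online, with probability $1-o(1)$ when $n=0.506k^2$.

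Passing from one pattern to all patterns is a problem about large deviations. A greedy algorithm shows that for $n\ge Ck^2$, with $C$ a large constant, each pattern is avoided with probability $e^{-\Omega(n/k)}$. When $n=O(k^2)$ this is too weak for a union bound over $k!$ patterns. He and Kwan suggested that the avoidance probability might be $o(1/k!)$ in this range, and went on to conjecture that it is at most $\exp(-k^{3/2+o(1)})$ when $n=1000k^2$ \cite[Conjecture~5.1]{HK}. This would be optimal by a construction of Fox~\cite{Fox}. They obtained the bound $\exp(-\Omega(k^{5/4}))$ for quasirandom patterns. However, their universality proof conditions on a typical event, and it does not improve the greedy bound for a general pattern.

Our main result removes the factor $\log\log k$ from their theorem and makes the failure probability superexponentially small.

\begin{thm}\label{thm:main}
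There is an absolute constant $c>0$ with the following property. Fix $\eps>0$, let $k$ be sufficiently large, and let $n\ge(1+\eps)k^2$. Then a uniformly random $\sigma\in\Sn_n$ satisfies
\[
\Pr(\sigma\text{ is not $k$-universal})\le\exp\Big(-\frac nk\cdot k^{c/\log\log k}\Big).
\]
\end{thm}

The factor $k^{c/\log\log k}$ exceeds every power of $\log k$. So for every $\pi\in\Sn_k$ and every $n\ge(1+\eps)k^2$, at most $n!/(k!)^{\omega(1)}$ permutations of length $n$ avoid $\pi$. As far as we know, no bound better than $e^{-\Theta(k)}$ was previously available for all patterns at any length $n=O(k^2)$.

Theorem~\ref{thm:main} does not reach the conjectured exponent $3/2$, and our second result exhibits an obstacle. The arguments in~\cite{HK} begin by replacing $\sigma$ with a uniformly random zero-one matrix, whose sides are $O(k)$ when $n=O(k^2)$. After this reduction, no fixed exponent larger than $1$ is attainable. Here a \emph{copy} of $\pi$ in a matrix is a set of $k$ positions, in distinct rows and columns, arranged in the pattern $\pi$.

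\begin{thm}\label{thm:matrix}
Fix a positive integer $C$. For all large $k$ there are a pattern $\pi\in\Sn_k$ and a set of at most $k^{1+O(\log\log\log k/\log\log k)}$ positions in a $Ck\times Ck$ matrix which meets every copy of $\pi$. Hence, with probability at least $\exp(-k^{1+o(1)})$, a uniformly random $Ck\times Ck$ zero-one matrix has no copy of $\pi$ among its ones.
\end{thm}

This is a feature of matrices of small size. Geneson~\cite{Gen} recently proved that a matrix of order $\exp(k^{o(1)})$ whose density of zeros is $k^{-1/2-o(1)}$ contains every pattern of length $k$, for suitable $o(1)$ terms.

\subsection{Discussion and proof outline}

We view $\sigma$ as a Poisson process in a square of side about $k$. As in~\cite{HK}, and in earlier work of Cibulka and Kyn\v{c}l~\cite{CK}, we search for $\pi$ many times by greedy scanning, and we want the searches to inspect different parts of the square. In those papers the searches are translates of one another, so they can overlap heavily if $\pi$ is self-similar. We instead design each search after seeing the set $Z$ used up by the earlier ones.

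This leads to a deterministic problem. Given a set $Z$ of area somewhat larger than $k$, we must arrange $k$ rectangles in the pattern $\pi$, each of area about $1$ or more, so that those which land in $Z$ have very large area. Very large rectangles can safely be assumed to be nonempty. This reduction is carried out in Section~\ref{sec:scan}.

We position the rectangles at random, from coarse scales to fine ones, and gradually enlarge those that appear to be heading for $Z$. (A coarse-to-fine refinement of interval partitions is also used in~\cite{Gen}, with much more room.) The difficulty is that enlarging some rectangles pushes others, possibly into $Z$. We can only afford to enlarge an endangered rectangle if few of its neighbours are endangered at the same time.

To arrange this, we randomly change the aspect ratios of the rectangles while preserving their areas. A relative change of $t$ causes displacements of order $t$ but costs only order $t^2$ in total length, so this randomness is cheap. It usually moves two neighbours relative to each other in two independent directions, which is what we need. The exception is when $\pi$ is nearly monotone between them. A parity argument shows that at a positive proportion of scales this exception is harmless, because the pattern itself then spreads out in the missing direction. The construction is given in Section~\ref{sec:layout} and its main estimate in Section~\ref{sec:crowd}. Section~\ref{sec:matrix}, which can be read independently, contains the proof of Theorem~\ref{thm:matrix}.

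Throughout, $k$ is sufficiently large, rectangles are axis-parallel, and distances in the plane are measured in the $\ell^\infty$ norm.

\section{Scanning along a layout}\label{sec:scan}

\begin{defn}
A \emph{layout} of $\pi\in\Sn_k$ is a family of rectangles $[x_i,x_i+a_i)\times[y_i,y_i+b_i)$, for $i\in[k]$, such that $x_i+a_i\le x_j$ whenever $i<j$, and $y_i+b_i\le y_j$ whenever $\pi(i)<\pi(j)$.
\end{defn}

The following is our main lemma.

\begin{lem}\label{lem:layout}
There is an absolute constant $c_0>0$ such that the following holds, with $D=k^{c_0/\log\log k}$ and some integer $Q=Q(k)$ satisfying $D\le Q\le k^{1/10}$. Let $\pi\in\Sn_k$, and let $Z$ be a union of at most $kQ^{10}$ closed unit squares of the integer grid. Then $\pi$ has a layout in $[0,k+3k/\log k]^2$ such that for every $i$:
\begin{enumerate}
\item[(1)] $1/Q\le a_i,b_i\le Q$;
\item[(2)] $a_ib_i\ge1-1/\log\log k$;
\item[(3)] if $(x_i,y_i)\in Z$ then $a_ib_i\ge D$.
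\end{enumerate}
\end{lem}

In this section we deduce Theorem~\ref{thm:main}. Fix $0<\eps\le1/10$, let $\Pi$ be a Poisson process of intensity $1+\eps$ in the plane, and let $\mathcal R=[0,(1+\eps)k]^2$. A finite set of points with distinct coordinates defines a permutation, so it makes sense to say that it contains a pattern. Call $\Pi$ \emph{well spread} if it meets every open rectangle in $\mathcal R$ which has area at least $D$ and both sides at least $1/Q$. The next proof counts sequences of local failures, in the spirit of Moser and Tardos~\cite{MT}.

\begin{lem}\label{lem:scan}
For each $\pi\in\Sn_k$, the probability that $\Pi$ is well spread and $\Pi\cap\mathcal R$ avoids $\pi$ is at most $k^{-kQ^2}$.
\end{lem}

\begin{proof}
Consider a layout given by Lemma~\ref{lem:layout}. Call $i$ \emph{large} if $a_ib_i\ge D$, and \emph{small} otherwise. For $j\in[k]$, \emph{thread $j$} starts at $x=x_j$ and handles $i=j,j+1,\dots$ in turn. If $i$ is large, it increases $x$ by $a_i$. If $i$ is small, it increases $x$ continuously until it meets a point of $\Pi$ with height in $[y_i,y_i+b_i)$. The thread \emph{succeeds}, and stops, if after handling $i$ we have $i=k$ or $x\le x_{i+1}$. It \emph{fails}, and stops, as soon as the total distance travelled for small indices reaches $Q^2$.

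While handling a small index $i$, the thread inspects only the rectangle
\begin{equation}\label{eq:inspect}
[x_i,x_i+Q^2]\times[y_i,y_i+b_i).
\end{equation}
Since the thread has not yet succeeded, the sum of $a_l$ over the earlier small indices $l\ge j$ is at most the distance travelled for them, which is less than $Q^2$. So the small indices reached by the thread belong to the longest initial run of small indices $i\ge j$ with $\sum a_i\le Q^2+Q$. There are at most $2Q^3$ of these.

The distances needed for these indices are independent exponential variables, with means $1/((1+\eps)b_i)\le a_i/(1+\eps/2)$. Each mean is at most $Q$, and their sum is at most $(1-\eps/3)Q^2$. An exponential variable $X$ with mean $\mu$ satisfies $\E e^{\lambda X}\le e^{\lambda\mu+2\lambda^2\mu^2}$ for $0\le\lambda\mu\le1/2$. Taking $\lambda=\eps/(12Q)$, we see that the thread fails with probability at most $e^{-\eps^2Q/72}\le k^{-2}$.

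If $\Pi$ is well spread and no thread fails, then $\Pi\cap\mathcal R$ contains $\pi$. Indeed, run thread $1$, and whenever a thread succeeds at some $i<k$, run thread $i+1$. For small $i$ take the point that was found. For large $i$ take any point in the open $a_i\times b_i$ rectangle that was skipped. All these points lie in $\mathcal R$, since $3k/\log k+Q^2<\eps k$.

Now fix one layout for each admissible $Z$. Given a sequence in $[k]^{kQ^2}$, start with $Z=\emptyset$ and do the following for each term $j$ in turn. Run thread $j$ in the layout for the current $Z$. Then, for each small index $i$ that it reached, expose the rectangle~\eqref{eq:inspect} and add to $Z$ all grid squares within distance $Q^2$ of $(x_i,y_i)$. Each round adds $O(Q^7)$ squares, so $Z$ remains admissible. By (3), the rectangles~\eqref{eq:inspect} of each round are disjoint from everything exposed in earlier rounds. So all $kQ^2$ threads fail with probability at most $k^{-2kQ^2}$.

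If $\Pi$ is well spread and $\Pi\cap\mathcal R$ avoids $\pi$, then each of our layouts has a failing thread, so there is a sequence for which all the threads fail. A union bound over the $k^{kQ^2}$ sequences finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Consider $\Pi$ on an $m\times m$ array of square pixels of side $1/(10Q)$, where $m=\lceil10Q(1+2\eps)k\rceil$. A \emph{hole} is a rectangle of pixels which has area at least $D/2$ and contains no point. While there is a hole, delete from the array all its rows or all its columns, whichever are fewer, and close up the gap. A hole of area $a$ costs a total thickness of at most $\sqrt a\le a/\sqrt{D/2}$.

If the deleted thickness ever exceeds $\eps k$, then we have found a sequence of holes with total area at least $\eps k\sqrt{D/2}$, corresponding to disjoint empty subsets of the original array. Each hole can be specified in at most $m^4$ ways, so the probability of this is at most
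\[
e^{-\eps k\sqrt{D/2}/2}\sum_{t\ge1}\big(m^4e^{-D/4}\big)^t\le e^{-\eps k\sqrt D/3}.
\]
Otherwise the final array covers a copy of $\mathcal R$ and has no hole, so its points are well spread. For each of the at most $4^m$ fixed choices of deleted rows and columns, the remaining points form a Poisson process. By Lemma~\ref{lem:scan}, the original points therefore fail to be $k$-universal with probability at most
\[
e^{-\eps k\sqrt D/3}+4^m\,k!\,k^{-kQ^2}\le2e^{-\eps k\sqrt D/3}.
\]

Let $p(n)$ be the probability that a random $\sigma\in\Sn_n$ is not $k$-universal, and note that $p$ is nonincreasing. With probability at least $1/2$ the array has at most $n_0=\lceil(1+7\eps)k^2\rceil$ points, so $p(n_0)\le4e^{-\eps k\sqrt D/3}$. For $n\ge n_0$, disjoint blocks of $n_0$ entries have independent uniform patterns, so $p(n)\le p(n_0)^{\lfloor n/n_0\rfloor}$. Since $\eps$ can be taken arbitrarily small, the theorem follows with $c=c_0/3$.
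\end{proof}

\section{Constructing layouts}\label{sec:layout}

In this section we prove Lemma~\ref{lem:layout}, apart from one estimate. Fix $\pi$ and $Z$. Let $\delta=10^{-4}$ and $R=6000/\delta^2$. Choose positive constants
\[
\gamma,\quad\omega,\quad1/M,\quad g_0
\]
in this order, each sufficiently small in terms of the previous ones. In this section and the next, implicit constants do not depend on these four parameters. Put
\[
\Lambda=\log k,\qquad K=\Lambda^{20/\delta},\qquad S_\ell=\frac{k}{\Lambda K^\ell}.
\]
Let $N$ be the largest integer with $S_N\ge k^{\delta/10}$, so that $N=\Theta(\log k/\log\log k)$, and let $Q=\lfloor e^{\delta^2N/1000}\rfloor$.

\begin{defn}
A \emph{draft at scale $S$} consists of the following data.
\begin{itemize}
\item A partition of $[k]$ into intervals, called \emph{columns}, and a partition of $[k]$ into preimages of intervals under $\pi$, called \emph{rows}. Columns are ordered by index and rows by the value of $\pi$. A \emph{cell} is a nonempty intersection of a column and a row.
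\item A \emph{mass} $\nu_i>0$ and a \emph{reserve} $E_i\ge1/\Lambda$ for each $i\in[k]$, both constant on cells. Writing $\nu(A)=\sum_{i\in A}\nu_i$, we require each column and each row to have mass in $[\Lambda S/2,3\Lambda S]$.
\item A \emph{stretch} $\alpha_I>0$ and a \emph{slot} $[x(I),x(I)+\alpha_I(\nu(I)+3S))$ for each column $I$. The slots are disjoint, correctly ordered, and contained in $[0,k+3k/\Lambda]$. Likewise, each row $J$ has a stretch $\beta_J$ and a slot starting at $y(J)$.
\end{itemize}
For $i$ in a cell $C=I\cap J$, let $X_i$ and $Y_i$ be the masses preceding $i$ in $I$ and in $J$, and let $P_i=(X_i,Y_i)$. The \emph{chart} of $C$ is the map $F_C(x,y)=(x(I)+\alpha_Ix,\ y(J)+\beta_Jy)$. Finally, let $g_i=\min(g_0,E_i/R)$, and call $G(A)=\sum_{i\in A}g_i\nu_i$ the \emph{budget} of a set $A$.
\end{defn}

Any choice of offsets $\tau_I,\tau_J\in[S,2S]$ for the columns and rows turns a draft into a layout. Writing $\tau_C=(\tau_I,\tau_J)$, we take
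\begin{equation}\label{eq:final}
(x_i,y_i)=F_C(P_i+\tau_C),\qquad a_i=\alpha_I\nu_i,\qquad b_i=\beta_J\nu_i .
\end{equation}
Accordingly we call $\alpha_I\beta_J\nu_i^2$ the \emph{area} of $i$. The reserve keeps track of the area that $i$ has gained, and $g_i$ controls how much of it is spent in one step.

The initial draft, at scale $S_0$, has one column and one row. Its masses and stretches equal $1$, its reserves equal $1/\Lambda$, and its slots start at $0$. We refine it $N$ times. Each step will change masses and stretches by factors in $[e^{-\gamma},e^\gamma]$. So these are always $k^{o(1)}$, and a single mass is negligible compared with $S_N$.

\subsection{The refinement step}

We now describe the random passage from scale $S$ to scale $S'=S/K$. Everything said about columns is also done for rows, and all random choices are independent.

\medskip\noindent\textbf{(a) Choosing a scale.}
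Cut each column into intervals of mass in $[\Lambda S',2.5\Lambda S']$. These are the \emph{new columns}. Let $T=\lfloor\log_M(K/\Lambda^{12})\rfloor$, and choose uniformly
\[
s\in\{S\Lambda^{-10}M^{-j}:0\le j<T\}\qquad\text{and}\qquad d\in\{1-\delta,\ 3/2\}.
\]
Note that $\Lambda^2S'\le s\le S\Lambda^{-10}$.

\medskip\noindent\textbf{(b) Changing aspect ratios.}
For each $r\in\{s,2s,4s,\dots\}$ with $r\le6\Lambda S$, set $\eta_r=(s/r)^{1/10}$ and $t_r=M\eta_r^9$, so that
\begin{equation}\label{eq:t}
t_rr=Ms/\eta_r,\qquad t_r^2r=M^2\eta_r^8s.
\end{equation}
Cut each column into \emph{$r$-blocks}: unions of consecutive new columns, all of mass at most $2\eta_rr$, and all but the last of mass at least $\eta_rr$. An \emph{$r$-window} is a union of consecutive $r$-blocks of one column which has mass at most $2r$ and budget at least $\omega s$. Windows for different $r$ are regarded as distinct. Each index lies in $O(\eta_r^{-2})$ $r$-windows. If an $r$-window exists then $2g_0r\ge\omega s$, so $\eta_r\le1/M$.

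For each $r$-window $W$ take $U_W$ uniform in $[-1,1]$, and let $\theta_W=t_rU_W+\log(\sinh(t_r)/t_r)$. Then $\E e^{-\theta_W}=1$ and $1\le\E e^{\theta_W}\le1+O(t_r^2)$. Let $\xi_i$ be the sum of $\theta_W$ over the column windows containing $i$, and let $\zeta_i$ be the corresponding sum for rows. Summing a geometric series gives $|\xi_i|,|\zeta_i|=O(M^{-6})$. The provisional width and height of $i$ are
\[
u_i=\nu_i(1-g_i)e^{\xi_i-\zeta_i},\qquad v_i=\nu_i(1-g_i)e^{\zeta_i-\xi_i}.
\]

We add padding so that these widths have no systematic drift. Let $\Delta_i=\E u_i-\nu_i\ge-g_i\nu_i$, where the expectation is over the $U_W$. For any interval $A$ in a column,
\[
\sum_{i\in A}\Delta_i\le-G(A)+\sum_r\ \sum_{r\text{-windows }W\text{ meeting }A}O(M^2\eta_r^8s)\le s.
\]
Indeed, since $s\le G(W)/\omega$, the windows inside $A$ contribute $O(M^{-4}G(A)/\omega)$. The other windows contain an endpoint of $A$, and contribute $O(M^{-4}s)$. Going along the column, let $p_i\ge0$ be the least number for which $\sum_{j\le i}(\Delta_j+p_j)\ge0$. Then $p_i\le g_i\nu_i$, and all these partial sums lie in $[0,s]$. Note that
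\begin{equation}\label{eq:uv}
u_i,\ v_i,\ u_i+p_i\in[(1-1/M)\nu_i,\ (1+1/M)\nu_i].
\end{equation}
Let $\tilde X_i$ be the sum of $u_j+p_j$ over the $j$ preceding $i$ in its column. Define $\tilde Y_i$ in the same way from the heights, and put $\tilde P_i=(\tilde X_i,\tilde Y_i)$. We \emph{abort} if, for some initial segment of a column or row, the padded length differs from the mass by more than $2S/\Lambda$.

\medskip\noindent\textbf{(c) Marking.}
Choose offsets $\tau_I,\tau_J$ uniformly in $[S,2S]$ for the old columns and rows. For $i$ in an old cell $C$, call $\tilde P_i+\tau_C$ the \emph{position} of $i$. Let $\mu_C(z,r)$ be the area of $F_C^{-1}(Z)\cap(z+[-r,r]^2)$. Say that $z\in F_C^{-1}(Z)$ is a \emph{thin point} of $C$ if
\[
\mu_C(z,Ms)\le M^d\mu_C(z,s).
\]
\emph{Mark} all the indices in a new cell inside $C$ if the position of its first index is within $3s$ of a thin point of $C$. Positions in a new cell differ by $O(\Lambda S')=o(s)$. So an index within $2s$ of a thin point is marked, and a marked index is within $4s$ of a thin point.

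\medskip\noindent\textbf{(d) Promoting.}
Cut each old column into \emph{groups}: unions of consecutive new columns, each with budget in $[\gamma s,3\gamma s]$. This is possible because an old column has budget $\Omega(S)$, while a new one has budget $o(s)$. The cuts depend only on $s$ and the draft. A group is \emph{crowded} if its marked indices have budget more than $\gamma s/R$. An index is \emph{promoted} if it is marked and neither its column group nor its row group is crowded. Set
\[
f_i=1-2g_i+Rg_i\one_{i\text{ promoted}},
\]
and let $\hat X_i$ be $\tilde X_i$ plus the sum of $u_j(f_j-1)$ over the $j$ preceding $i$ in its group. By~\eqref{eq:uv}, this sum is $O(\gamma s)$, and the sum over a whole group is nonpositive. Hence the intervals $[\hat X_i,\hat X_i+u_if_i)$ in a column are disjoint and correctly ordered.

\medskip\noindent\textbf{(e) The new draft.}
Choose further offsets $\tau'_I,\tau'_J$ uniformly in $[0,s]$. For every $i$, let
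\[
\nu_i'=\nu_i(1-g_i)f_ie^{-\xi_i-\zeta_i},\qquad E_i'=E_i-7g_i+Rg_i\one_{i\text{ promoted}}+1/\Lambda .
\]
For a new column $I'\subseteq I$ with first index $i$, let
\[
\alpha_{I'}=\frac{\alpha_Ie^{2\xi_i}}{1+6/\Lambda},\qquad x(I')=x(I)+\alpha_I(\hat X_i+\tau_I+\tau'_I).
\]
For rows we use $\zeta_i$ in place of $\xi_i$.

\begin{lem}\label{lem:valid}
The step aborts with probability at most $1/k$. Otherwise it produces a draft at scale $S'$, and the logarithm of the area of each index $i$ increases by at least $E_i'-E_i-13/\Lambda$.
\end{lem}

\begin{proof}
We use McDiarmid's inequality~\cite{McD}: if changing the $j$th of several independent variables changes a function by at most $c_j$, then the function deviates from its mean by more than $x$ with probability at most $2\exp(-2x^2/\sum c_j^2)$. Fix $s$ and consider the padded length of an initial segment of a column $I$. Its mean is within $s$ of the mass. Changing $U_W$, for a column or row $r$-window $W$, changes it by $O(t_r\nu(W\cap I))$. By~\eqref{eq:t}, each of these bounds is $O(Ms^{0.9}(\Lambda S)^{0.1})\le S\Lambda^{-8}$, and their sum is $O(\Lambda S)$. So a deviation of $S/\Lambda$ has probability $e^{-\Omega(\Lambda^5)}$. There are $2k$ initial segments in all, which proves the first assertion.

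The numbers $\xi_i$, $\zeta_i$ and $f_i$ are constant on new columns, new rows and new cells respectively. So the new masses and reserves are constant on new cells. Masses and stretches change by factors in $[e^{-\gamma},e^\gamma]$, so the new columns and rows have admissible masses, and $E_i'\ge1/\Lambda$ because $7g_i\le E_i$. The slot of $I'$ has length
\[
\alpha_{I'}(\nu'(I')+3S')\le(1+6/\Lambda)\alpha_{I'}\nu'(I')=\alpha_I\sum_{i\in I'}u_if_i .
\]
Thus the new slots are disjoint and ordered, and if we did not abort they lie inside the old ones. Finally, the area of $i$ is multiplied by $(1-g_i)^2f_i^2/(1+6/\Lambda)^2$, whose logarithm is at least $-7g_i+Rg_i\one_{i\text{ promoted}}-12/\Lambda$.
\end{proof}

\subsection{Indices that land in $Z$}

Fix $z\in Z$ and a draft at scale $S$. For a cell $C=I\cap J$ write $z_C=F_C^{-1}(z)$. Say that $i\in C$ \emph{sees} $z$ if
\[
z_C-P_i\in[(1-\gamma)S,(2+\gamma)S]^2 .
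\]
In this case let $w_i(z)=\nu_i/(\alpha_I\beta_JS^2)$, and otherwise let $w_i(z)=0$. If the offsets in~\eqref{eq:final} are uniformly random, then the density of $(x_i,y_i)$ at $z$ is at most $w_i(z)/\nu_i$. Call $C$ \emph{good for $z$} if
\[
\mu_C(z_C,S)\le K^{1+\delta}\mu_C(z_C,2S').
\]
Let $w_i'(z)$ be the weight after one step, taken to be zero if the step aborts. The next lemma says that the step hardly attracts indices towards $z$, and that in a good cell a constant proportion of those approaching $z$ are promoted.

\begin{lem}\label{lem:step}
Every cell $C$ satisfies $\E\sum_{i\in C}w_i'(z)\le(1+O(\gamma))\sum_{i\in C}w_i(z)$. If $C$ is good for $z$, then also
\[
\E\sum_{i\in C}w_i'(z)\one_{i\text{ not promoted}}\le(1-\delta/4)\sum_{i\in C}w_i(z).
\]
\end{lem}

We postpone its proof to Section~\ref{sec:crowd}.

\begin{proof}[Proof of Lemma~\ref{lem:layout}]
Perform $N$ steps, and then form the layout~\eqref{eq:final} with uniformly random offsets. With probability $1-o(1)$ no step aborts. In that case $a_i,b_i\in[e^{-2\gamma N},e^{2\gamma N}]$, which gives (1). By Lemma~\ref{lem:valid}, the final reserves satisfy
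\begin{equation}\label{eq:area}
\log(a_ib_i)\ge E_i-13(N+1)/\Lambda,
\end{equation}
which gives (2).

Let $n_i$ count the promotions of $i$. We first show that $n_i\ge\delta^2N/100$ forces a large area. Consider
\[
\psi(E)=\int_{1/\Lambda}^E\frac{dx}{\min(g_0,x/R)}\le O(\log\Lambda)+E/g_0.
\]
A step decreases $\psi(E_i)$ by at most $14$, and a step with a promotion increases it by at least $R/4$. So if $n_i\ge\delta^2N/100$, then finally $\psi(E_i)\ge N$, and hence $E_i\ge g_0N/2$. By~\eqref{eq:area}, we then have $a_ib_i\ge D$, provided that $c_0$ is small enough. We also choose $c_0$ so that $D\le Q$.

For $z\in Z$, let $m_i(z)$ count the steps at which the cell of $i$ is good for $z$. We claim that finally $m_i(z)\ge\delta N/2$. Consider the area of the part of $Z$ in the rectangle centred at $z$ with half-sides $\alpha_IS$ and $\beta_JS$, where $I\cap J$ is the current cell of $i$. It starts at most $k^{1+o(1)}$ and ends at least $1$. Since stretches less than double in each step, it never increases, and it drops by a factor of at least $K^{1+\delta}$ whenever the cell is not good. The claim follows because $K^N=k^{1-\delta/10-o(1)}$.

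Now let $\Phi_\ell(z)$ be the value of
\[
\sum_iw_i(z)\,2^{-n_i}(1+\delta/8)^{m_i(z)}
\]
after $\ell$ steps, or zero if we have aborted. The counters $n_i$ and $m_i(z)$ are constant on cells. Applying Lemma~\ref{lem:step} to each cell, and averaging its two bounds when the cell is good, we get $\E\Phi_{\ell+1}(z)\le(1+O(\gamma))\E\Phi_\ell(z)$. Initially at most $2S_0$ indices see $z$, so $\Phi_0(z)\le2\Lambda/k$.

The final masses are at least $e^{-\gamma N}$. So the expected number of $i$ with $(x_i,y_i)\in Z$ and $n_i<\delta^2N/100$ is at most
\[
e^{\gamma N}\,2^{\delta^2N/100}(1+\delta/8)^{-\delta N/2}\int_Z\E\Phi_N(z)\,dz
\le2\Lambda\exp\Big(O(\gamma N)+\frac{\delta^2N}{50}-\frac{\delta^2N}{17}\Big)=o(1).
\]
Here we used that $Z$ has area at most $kQ^{10}\le ke^{\delta^2N/100}$. Thus with positive probability (3) holds as well.
\end{proof}

\section{Crowded groups are rare}\label{sec:crowd}

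It remains to prove Lemma~\ref{lem:step}. Fix $z\in Z$ and a cell $C$, and let $g$ be the common value of $g_i$ on $C$. Let $V$ be the set of $i\in C$ which see $z$, and let
\[
V^\circ=\big\{i\in C:z_C-P_i\in[(1-\gamma/2)S,(2+\gamma/2)S]^2\big\}.
\]
Note that $s/g\le R\Lambda s=o(S)$. So if $i\in V^\circ$ and $j\in C$ satisfy $|P_j-P_i|=O(s/g)$, then $j\in V$.

We first record the diagonal directions along which the pattern is concentrated near an index. For $i\in C$ and any real $s>0$, let $\Sigma_s(i)$ be the set of signs $\chi\in\{1,-1\}$ for which the set
\begin{equation}\label{eq:diag}
\big\{j\in C:\ |X_j-X_i|\le s/g,\quad|(Y_j-Y_i)-\chi(X_j-X_i)|\le sg^{-0.95}\big\}
\end{equation}
has mass at least $\omega s/g$. Let $L=\log_M(1/g)$, which we may assume is at least $1000$. Put $h=\lfloor L/100\rfloor$ and $m=\lceil0.95L/h\rceil$. Then $m\le107$ and
\begin{equation}\label{eq:lag}
0.95L\le mh<(m+1)h\le L-1 .
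\end{equation}
Say that $s$ is \emph{settled} for $i$ if
\[
\Sigma_s(i)\subseteq\Sigma_{sM^{-mh}}(i)\cup\Sigma_{sM^{-(m+1)h}}(i).
\]

\begin{lem}\label{lem:settled}
For every $i\in C$, at least $T/250$ of the $T$ possible values of $s$ are settled.
\end{lem}

\begin{proof}
Suppose that none of the scales $sM^{-jh}$, for $0\le j\le2m$, is settled. For each $j$ choose a sign $\chi_j$ witnessing this. Then $\chi_j\ne\chi_{j'}$ whenever $j'-j\in\{m,m+1\}$. This is a proper two-colouring of the odd cycle given by $j\mapsto j+m\pmod{2m+1}$, which is impossible. So any $(2m+1)h$ consecutive scales include $h$ settled ones. The lemma follows since $2m+1\le215$ and $(2m+1)h\le2L\le T/100$.
\end{proof}

For fixed $s$ and $d$, an index $i\in C$ and a point $q$ in the plane, let $\Pr_{i,q}$ denote the law of parts (b)--(d) of the step when $\tau_C$ is set equal to $q-\tilde P_i$, so that the position of $i$ is $q$. All other random choices keep their distributions, and the instruction to abort is ignored.

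\begin{lem}\label{lem:crowd}
Fix $s$, $d$ and $q$. Let $V^*=V^\circ$ if $d=1-\delta$, and let $V^*$ be the set of $i\in V^\circ$ for which $s$ is settled if $d=3/2$. Then
\[
\sum_{i\in V^*}\nu_i\Pr\nolimits_{i,q}(\text{a group of $i$ is crowded})=O(\omega/\gamma)\,\nu(V).
\]
\end{lem}

\begin{proof}
We begin by showing that the thin points of any cell are sparse. In a square of side $Ms/2$, take a maximal set of thin points at pairwise distances more than $2s$. The squares of radius $s$ around these points are disjoint, and all lie within distance $Ms$ of each of the points. Applying the definition of thinness to the point whose square contains the least area of the preimage of $Z$, we see that there are at most $M^d$ points. So, in any square of side $Ms$, the points within $O(s)$ of a thin point are covered by $O(M^d)$ squares of side $s$. Covering a segment or a parallelogram by squares of side $Ms$ gives the following two facts.
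\begin{itemize}
\item[(F1)] A uniform point of a segment of length $\Omega(Ms)$ is within $O(s)$ of a thin point with probability $O(M^{d-1})$.
\item[(F2)] A uniform point of a parallelogram containing a disc of radius $\Omega(Ms)$ is within $O(s)$ of a thin point with probability $O(M^{d-2})$.
\end{itemize}

Let $\Gamma_i$ be the union of the two groups of $i$, so that $G(\Gamma_i)\le6\gamma s$. By Markov's inequality,
\begin{equation}\label{eq:markov}
\Pr\nolimits_{i,q}(\text{a group of $i$ is crowded})\le\frac{R}{\gamma s}\sum_{j\in\Gamma_i}g_j\nu_j\Pr\nolimits_{i,q}(j\text{ is marked}).
\end{equation}
For $j\in\Gamma_i$, let $A$ be the set of $l$ with $\min(i,j)\le l<\max(i,j)$, and let $B$ be the set of $l$ with $\min(\pi(i),\pi(j))\le\pi(l)<\max(\pi(i),\pi(j))$. Call $j$ \emph{close} to $i$ if they share a column and $G(A)<\omega s$, or share a row and $G(B)<\omega s$. The close indices have budget $O(\omega s)$. We call the other members of $\Gamma_i$ the \emph{partners} of $i$.

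Suppose that a partner $j$ shares a column with $i$. Take $r\in\{s,2s,4s,\dots\}$ with $\nu(A)\le r<2\nu(A)$, and write $\eta_A=\eta_r$ and $t_A=t_r$. The union $A^+$ of the $r$-blocks meeting $A$ is an $r$-window, and $\nu(A^+\setminus A)\le8\eta_A\nu(A)$. The variable $U_{A^+}$ multiplies the widths in $A^+$ by $e^{t_AU_{A^+}}$, and divides the heights by the same factor. By~\eqref{eq:t}, linearising these factors changes positions by $O(t_A^2r)=O(s)$. So if we vary only $U_{A^+}$, then up to an error of $O(s)$ the position of $j$ is uniform on a segment, whose horizontal extent is $\Theta(Ms/\eta_A)$ and whose vertical extent is $O(Ms/\eta_A)$. If $j$ shares a row with $i$, we define $\eta_B$, $t_B$ and $B^+$ symmetrically.

When $d=1-\delta$, (F1) now shows that each partner is marked with probability $O(M^{-\delta})$. So the sum in~\eqref{eq:markov} is $O(\omega s)$, and we are done. From now on let $d=3/2$. We distinguish three kinds of partners.

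\medskip\noindent\emph{Partners outside $C$.}
Say $j$ lies in the column of $i$ but in a different row. Vary $U_{A^+}$ together with the offset of that row, which moves $j$ vertically over a length $S$. By (F2), $j$ is marked with probability $O(M^{-1/2})$.

\medskip\noindent\emph{Unaligned partners in $C$.}
For a partner $j\in C$, let $\eta=\max(\eta_A,\eta_B)$. Call $j$ \emph{aligned} if
\[
\nu(A\cap B)\ge(1-10\eta)\max(\nu(A),\nu(B)).
\]
Suppose that $j$ is not aligned, and by symmetry that $\nu(A)\ge\nu(B)$. Then $\nu(A\setminus B^+)\ge2\eta\nu(A)$. Condition on all the window variables except $U_{A^+}$ and $U_{B^+}$, and let $u(\cdot)$ and $v(\cdot)$ denote total widths and heights when these two variables are zero. The vector $(|\tilde X_j-\tilde X_i|,|\tilde Y_j-\tilde Y_i|)$ equals a constant plus $U_{A^+}\mathbf a+U_{B^+}\mathbf b+O(s)$, where
\[
\mathbf a=t_A\big(u(A),\,-v(B\cap A^+)\big),\qquad\mathbf b=t_B\big(-u(A\cap B^+),\,v(B)\big).
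\]
By~\eqref{eq:uv} we have $u(A\cap B^+)\le(1-\eta)u(A)$, and therefore
\[
\det(\mathbf a,\mathbf b)\ge\eta\,t_At_B\,u(A)v(B)=\Omega(\eta|\mathbf a||\mathbf b|).
\]
The shorter of $\mathbf a$ and $\mathbf b$ has length $\Theta(Ms/\eta)$, so the parallelogram they span contains a disc of radius $\Omega(Ms)$. By (F2), $j$ is again marked with probability $O(M^{-1/2})$.

\medskip\noindent\emph{Aligned partners.}
The \emph{sign} of an aligned partner $j$ is the sign $\chi$ of $(j-i)(\pi(j)-\pi(i))$. The set $A\cap B$ lies in $C$ and in a single group, so its mass is at most $3\gamma s/g$. Hence $\nu(A),\nu(B)\le s/g$, and
\[
|\nu(A)-\nu(B)|=O\big(s^{0.1}\nu(A)^{0.9}\big)\le sg^{-0.95}.
\]
That is, $j$ belongs to the set~\eqref{eq:diag}. So the aligned partners whose sign is not in $\Sigma_s(i)$ have budget $O(\omega s)$.

For the remaining aligned partners we average over $i$. A \emph{$\chi$-tube} is the set of $j\in C$ for which $(X_j,Y_j-\chi X_j)$ lies in a given rectangle of the $Ms\times s$ grid. A tube is \emph{heavy} if its mass is at least $\omega^2Ms$. Call $i\in V^*$ \emph{exceptional} if, for some $\chi\in\Sigma_s(i)$, the $\chi$-tube of $i$ is not heavy.

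We claim that the exceptional indices have mass $O(\omega)\nu(V)$. Since $s$ is settled for $i$, such a sign $\chi$ lies in $\Sigma_{s^*}(i)$ for some $s^*\in\{sM^{-mh},sM^{-(m+1)h}\}$. Fix one of the four choices of $\chi$ and $s^*$, and consider only the exceptional indices of this type. Put $\rho=s^*/g$. By~\eqref{eq:lag}, we have $\rho\ge Ms$ and $s^*g^{-0.95}\le s$. In the coordinates $(X,Y-\chi X)$, a rectangle of the $\rho\times s$ grid meets $O(\rho/(Ms))$ tubes, so the exceptional indices in it have mass $O(\omega^2\rho)$. If it contains an exceptional index, then by the definition of $\Sigma_{s^*}$, it and its eight neighbours contain mass at least $\omega\rho$, all of which belongs to $V$. Summing over rectangles proves the claim.

Now let $H$ be a heavy $\chi$-tube meeting $V^\circ$, so that $H\subseteq V$. Since $2g_0Ms<\gamma s$, the tube meets at most two column groups and two row groups. So the partners of its members have total budget $O(\gamma s)$. Suppose that $j$ is an aligned partner, of sign $\chi$, of some $i_0\in H$. For every $i\in H$, by~\eqref{eq:uv}, the position of $j$ under $\Pr_{i,q}$ is
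\[
q+\tilde P_j-\tilde P_i=q+(\tilde P_j-\tilde P_{i_0})-(X_i-X_{i_0})(1,\chi)+O(s).
\]
The intervals $[X_i,X_i+\nu_i)$ are disjoint and have length $o(s)$. So we can bound a sum over $i\in H$ with weights $\nu_i$ by an integral in which $X_i-X_{i_0}$ ranges over $[-2Ms,2Ms]$, at the cost of another error of $O(s)$ in the position. Vary also the variable $U_{A^+}$ belonging to the pair $i_0,j$. Up to $O(s)$, this moves $\tilde P_j-\tilde P_{i_0}$ along a segment of length $\Omega(Ms)$ in the direction $(u(A),-\chi v(B\cap A^+))$. This direction makes an angle of at least $45^\circ$ with the line spanned by $(1,\chi)$. Thus (F2) gives
\[
\sum_{i\in H}\nu_i\Pr\nolimits_{i,q}(j\text{ is marked})=O(Ms\cdot M^{-1/2})=O(\omega^{-2}M^{-1/2})\,\nu(H).
\]
Multiply by $g_j\nu_j$ and sum over $j$, $H$ and $\chi$. The total is $O(\omega s)\nu(V)$, as $M$ is large.

\medskip
Altogether, the sums in~\eqref{eq:markov}, weighted by $\nu_i$ and added over the non-exceptional $i\in V^*$, come to $O(\omega s)\nu(V)$. For exceptional $i$ we bound the probability by $1$. This proves the lemma.
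\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:step}]
Let $i\in C=I\cap J$, and condition on everything except $\tau'=(\tau_I',\tau_J')$. This determines $\nu_i'$, the new stretches $\alpha',\beta'$ of $i$, and whether $i$ is promoted. After the step, $i$ sees $z$ exactly when $z$ lies in a certain rectangle of area $\alpha'\beta'(1+2\gamma)^2S'^2$. In the chart of $C$, this rectangle is translated by $\tau'$, and it lies within $O(\gamma s)$ of $\tilde P_i+\tau_C+\tau'$. So the conditional expectation of $w_i'(z)$ is at most $(1+O(\gamma))\nu_i/(\alpha_I\beta_Js^2)$. Moreover, it is zero unless the position of $i$ lies in a certain square $\mathcal B_s$ of side $(1+O(\gamma))s$, which does not depend on $i$ and lies within $2s$ of $z_C$. If the step does not abort, this can only happen for $i\in V^\circ$.

Next integrate over $\tau_C$, whose density is at most $S^{-2}$, substituting $q=\tilde P_i+\tau_C$. We obtain $\E w_i'(z)\le(1+O(\gamma))w_i(z)$, which proves the first assertion. We also obtain
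\begin{equation}\label{eq:last}
\E\sum_{i\in C}w_i'(z)\one_{i\text{ not promoted}}\le\frac{1+O(\gamma)}{\alpha_I\beta_JS^2}\ \E_{s,d,q}\sum_{i\in V^\circ}\nu_i\Pr\nolimits_{i,q}(i\text{ is not promoted}),
\end{equation}
where $q$ is uniform in $\mathcal B_s$.

Suppose that $C$ is good for $z$. Call $(s,d)$ \emph{favourable} for $i$ if it makes $z_C$ a thin point, and either $d=1-\delta$ or $s$ is settled for $i$. We claim that this has probability at least $\delta/2$ for every $i$. The numbers
\[
d(s)=\log_M\big(\mu_C(z_C,Ms)/\mu_C(z_C,s)\big)
\]
are nonnegative, and their sum over the $T$ scales is at most $(1+\delta)\log_MK\le(1+2\delta)T$. If at least $\delta T$ of them are at most $1-\delta$, the claim holds. Otherwise at most $8\delta T$ of them exceed $3/2$. Then by Lemma~\ref{lem:settled}, at least $(1/250-8\delta)T\ge\delta T$ settled scales have $d(s)\le3/2$, and again the claim holds.

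If $(s,d)$ is favourable for $i$, then $i$ is marked under $\Pr_{i,q}$, so it is promoted unless one of its groups is crowded. By Lemma~\ref{lem:crowd}, the expectation on the right of~\eqref{eq:last} is at most
\[
(1-\delta/2)\nu(V^\circ)+O(\omega/\gamma)\nu(V)\le(1-\delta/3)\nu(V).
\]
Since $\sum_{i\in C}w_i(z)=\nu(V)/(\alpha_I\beta_JS^2)$, the second assertion follows.
\end{proof}

\section{An obstruction in the matrix model}\label{sec:matrix}

In this section we prove Theorem~\ref{thm:matrix}. Our pattern is built around a hierarchy of runs which are alternately increasing and decreasing. As on a vernier scale, a family of parallel lines with a slightly mismatched period must line up with some block of a run. That block is itself a run in the opposite direction, so it lies close to one line. The pattern also has extra points, which prevent a copy from escaping these lines too often. Notation from the previous two sections is not retained, and implicit constants may depend on $C$.

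\begin{proof}[Proof of Theorem~\ref{thm:matrix}]
For an integer $K$, put $\phi=(\log K)/K$ and $H=\lceil C'/\phi\rceil$, where $C'$ is large in terms of $C$. For a word $u\in[K]^K$, let $\bar u$ be obtained by replacing each letter $a$ in an even position with $K+1-a$. Call a pair of words $(u,v)$ an \emph{edge} if $v$ differs from $\bar u$ in at most $H$ positions. The edges form a regular bipartite graph, of some degree $\Delta\le2^KK^H=e^{O(K)}$. Take the largest $K$ with $K^K\Delta\le k$. Then $k/K^K=e^{O(K)}$ and $K=(1+o(1))\log k/\log\log k$.

Take $\lfloor k/(K^K\Delta)\rfloor$ points for each edge $(u,v)$. Order them horizontally by the lexicographic order of $u$ and vertically by that of $v$, breaking ties arbitrarily. Let $\pi\in\Sn_k$ be any pattern containing the resulting permutation.

Consider a copy of $\pi$ in $[Ck]^2$. We can cut $[0,Ck]$ into lexicographically ordered intervals $X_u$, each of length at least $k/(2K^K)$, such that $X_u$ contains the horizontal coordinates of the points with first word $u$. Define $Y_v$ similarly, and extend the notation to prefixes by taking unions. We will choose nested rectangles $R_0\supseteq\dots\supseteq R_K$, where $R_\ell=X_u\times Y_v$ for some prefixes $u,v$ of length $\ell$. Write its sides as $\alpha_\ell k/K^\ell$ and $\beta_\ell k/K^\ell$. Then $\alpha_0=\beta_0=C$, and always $\alpha_\ell,\beta_\ell\ge1/2$.

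The rectangle $R_\ell$ has a $K\times K$ grid of children. Let $p_1,\dots,p_K$ and $q_1,\dots,q_K$ be their widths and heights, each sequence normalised to have mean $1$. Call step $\ell$ \emph{regular} if all these numbers are at least $1-\phi$. At an irregular step, let $R_{\ell+1}$ be a child of least width and least height. Then $\alpha_{\ell+1}\beta_{\ell+1}\le(1-\phi)\alpha_\ell\beta_\ell$.

For every $\ell$, round $\alpha_\ell$ and $\beta_\ell$ up to powers $\alpha_\ell^*$ and $\beta_\ell^*$ of $1+1/K$, and let
\[
f_\ell(x,y)=\frac{K^{\ell+1}}{2(1+2/K)k}\Big(\frac{x}{\alpha_\ell^*}+(-1)^\ell\frac{y}{\beta_\ell^*}\Big).
\]
At a regular step we choose among the diagonal children $(i,i')$, where $i'=i$ if $\ell$ is even and $i'=K+1-i$ if $\ell$ is odd. These form a chain with successive corners $z_0,\dots,z_K$, from left to right. We have $f_\ell(z_K)-f_\ell(z_0)\le K/(1+2/K)\le K-1$. So there is a first $i\ge1$ with $f_\ell(z_i)-i<\lfloor f_\ell(z_0)\rfloor$, and we let $R_{\ell+1}$ be the child $(i,i')$.

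For this child $f_\ell(z_i)-f_\ell(z_{i-1})<1$, so $p_i+q_{i'}\le2+O(1/K)$. This implies that $\alpha_{\ell+1}\beta_{\ell+1}\le(1+O(1/K))\alpha_\ell\beta_\ell$. By regularity, it also implies that $p_i,q_{i'}=1+O(\phi)$. It follows that $f_\ell(z_i)-f_\ell(z_{i-1})=1-O(\phi)$, so $f_\ell(z_{i-1})$ is within $O(\phi)$ of an integer. Therefore $f_\ell$ is within $O(\phi)$ of $\mathbb Z+1/2$ along the whole of the diagonal of $R_{\ell+1}$ which avoids $z_{i-1}$.

These bounds on $\alpha_\ell\beta_\ell$ show that $\alpha_\ell,\beta_\ell=\Theta(1)$ throughout, and that there are $O(1/\phi)$ irregular steps. This is at most $H$ if $C'$ is large enough. So $R_K$ corresponds to an edge, and contains a point $z$ of our copy.

Suppose that steps $\ell$ and $\ell+1$ are both regular. At step $\ell+1$, the sum of the first $i$ normalised widths or heights is within $\phi K$ of $i$. So $R_{\ell+2}$ lies within $O(\phi k/K^{\ell+1})$ of the diagonal of $R_{\ell+1}$ considered above, and
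\begin{equation}\label{eq:bohr}
f_\ell(z)\text{ is within }O(\phi)\text{ of }\mathbb Z+1/2 .
\end{equation}
This holds for all but at most $2H$ of the values $\ell=0,\dots,K-2$.

Finally, we count the points $z$ that can arise from some copy. Record the set of regular steps and all the pairs $(\alpha_\ell^*,\beta_\ell^*)$. There are $O(\log^2K)$ options for the next pair after a regular step, and $O(K^2)$ after an irregular one. So there are $(\log K)^{O(K)}$ records. Fix a record and the vertical coordinate of $z$. If a horizontal interval of length $k/K^{\ell+1}$ is cut into $K$ equal parts, then only $O(\log K)$ parts are compatible with~\eqref{eq:bohr}. So the number of possible horizontal coordinates is at most
\[
CK\cdot O(\log K)^K\cdot K^{2H}\cdot(k/K^K+1)=(\log K)^{O(K)}.
\]
In all there are at most $k(\log K)^{O(K)}=k^{1+O(\log\log\log k/\log\log k)}$ possible points $z$, and every copy of $\pi$ uses one of them. A uniformly random matrix is zero at all these positions with probability $\exp(-k^{1+o(1)})$.
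\end{proof}

\section{Concluding remarks}

We have shown that a random permutation of length $(1+\eps)k^2$ fails to be $k$-universal with probability at most $\exp(-k^{1+c/\log\log k})$. We have not proved the bound $\exp(-k^{3/2+o(1)})$ conjectured by He and Kwan. A natural next target is $\exp(-k^{1+c})$. Our argument gains a constant factor in each refinement step, and each step uses up a polylogarithmic range of scales. A polynomial gain would require progress in every bounded range of scales.

Theorem~\ref{thm:matrix} does not disprove the conjecture for permutations. Its proof relies on the fact that $t$ points of a pattern occupy at least $t$ columns of the matrix. In a Poisson process there is no such constraint, because a few rectangles can be made much narrower if they are also made taller. The theorem suggests that a proof of the conjecture will have to exploit this freedom.

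Lastly, the constant $1$ in the length $(1+\eps)k^2$ comes from scanning along fixed horizontal bands in Lemma~\ref{lem:scan}. It would be interesting to know whether the failure probability is superexponentially small as soon as $n$ exceeds the threshold for $k$-universality by a factor of $1+\eps$.

\end{document}
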